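# Genus one Gopakumar–Vafa integrality for Calabi–Yau fivefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 2008 conjecture of Pandharipande and Zinger that the genus one Gopakumar–Vafa invariants of a Calabi–Yau fivefold are integers. We also prove that, for a Calabi–Yau manifold of any dimension, the exponential of 24 times the genus one potential has integer coefficients. The proofs apply a weighted simplification of stable maps, resembling one introduced by Cela and Doan for fixed-domain curve counts, to the inertia stack of the moduli space.

## 1. Introduction

Let $X$ be a smooth complex projective $r$-fold with $K_X\cong\mathcal O_X$. Put
$$N_{1,\beta}=\deg[\overline M_{1,0}(X,\beta)]^{\rm vir},\qquad F_1=\sum_{\beta\ne0}N_{1,\beta}q^\beta,\qquad \sigma(d)=\sum_{i\mid d}i .$$
For $r=5$, Pandharipande and Zinger [PZ] define rational numbers $n_{1,\beta}$ by
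$$F_1=\sum_{\beta\neq0}n_{1,\beta}\sum_{d\ge1}\frac{\sigma(d)}d q^{d\beta}-\frac1{24}\sum_{\beta\ne0}a_\beta\log(1-q^\beta).\tag{1}$$
Here $a_\beta$ is a virtual version of the Chern number $2c_2-c_1^2$ of the surface parametrizing embedded rational curves of class $\beta$. It is defined from the genus zero Gromov–Witten invariants by a recursion recalled in §4. Conjecture 1 of [PZ] states that $n_{1,\beta}\in\mathbb Z$.

**Previous results.**

- Ionel and Parker [IP] proved Gopakumar–Vafa integrality for threefolds, and in genus zero in all dimensions. Chou [Ch] gave an algebraic proof in genus zero.
- The genus one conjecture of Klemm and Pandharipande [KP] for fourfolds was recently proved by Karpov and Thimm [KT]. They deduce it from a correspondence with stable pair invariants, which are specific to dimension four.
- For fivefolds, the conjecture was checked numerically for the septic up to degree 100 and for local $\mathbb P^2$ up to degree 200 [PZ], and for complete intersections in low degree [Po]. To my knowledge it has remained open.
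- For $r\geq 6$, [KP] and [PZ] expect integrality statements but do not formulate them.

**Theorem A.** *For every Calabi–Yau fivefold and every $\beta\neq0$, we have $n_{1,\beta}\in\mathbb Z$ and $a_\beta\in3\mathbb Z$.*

The invariants of a fivefold vanish in genus at least two. Together with the genus zero result, Theorem A therefore gives Gopakumar–Vafa integrality for projective fivefolds in all genera.

**Theorem B.** *Let $X$ be Calabi–Yau of any dimension. Write $F_1=\sum_\beta\nu_\beta\sum_d\frac{\sigma(d)}dq^{d\beta}$. Let $\mathbb E$ be the Hodge line bundle and $p(y)=(1-y^4)(1-y^6)/(1-y)^2\in\mathbb Z[y]$. Then*
$$24\sum_{d\gamma=\beta}\sigma(d)\,\nu_\gamma=\chi\big(\overline M_{1,0}(X,\beta),\,p(\mathbb E)\otimes\mathcal O^{\rm vir}\big).$$
*Hence $24\nu_\beta\in\mathbb Z$, and $\exp(24F_1)=\prod_{\beta,k}(1-q^{k\beta})^{-24\nu_\beta}$ has integer coefficients.*

**Method.** Cela and Doan [CD], refining a construction of McDuff and Salamon, replace a non-simple stable map by a simpler one. The genus may change, but weights on the components preserve the homology class. The bad locus then maps to a fibre product of the space of simplified maps with a Hurwitz space that does not depend on the target. They conclude by a dimension count and an induction.

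A similar picture arises on taking quotients of stable maps with an automorphism, which are the source of denominators. Here the fibre product description is exact, virtual classes included (§3). A dimension count evaluates the simplifications of genus one. Those of genus zero contribute a universal expression, which we control using the toric fivefold $xy=z_0z_1z_2z_3$ (§§5–6).

Deducing integrality from the Kawasaki–Riemann–Roch formula follows the genus zero work [GT, CL, Ch]. Determining universal expressions on local models is in the spirit of [KP, Pa, KT].

## 2. Setting and tools

Fix an ample line bundle $H$ on $X$. Let $\Lambda\subset H_2(X,\mathbb Z)$ be the monoid of effective classes, and put $h(\beta)=H\cdot\beta$. Cohomology has complex coefficients.

A **target** is a smooth quasi-projective $r$-fold $Z$ with a volume form, a line bundle $H$, and an additive *label* map from its effective curve classes to $\Lambda$. We require $H\cdot d=h(\text{label of }d)>0$ for $d\neq0$. Write $M_g(Z,\beta)$ for the stack of unmarked stable maps whose class has label $\beta$.

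Our targets are $X$ itself and certain toric varieties. On the latter, a torus $T$ preserves all the data and has proper fixed loci in $M_g(Z,\beta)$, and integrals are equivariant.

Write $\chi(M,W)$ for the Euler characteristic of $W\otimes\mathcal O^{\rm vir}$. For $Z=X$ it is an integer. For a toric target, the Chern character of the equivariant Euler characteristic is a series of homogeneous rational functions, and $\chi(M,W)$ denotes its term of degree zero.

For $\beta\ne0$, let $\mathfrak M_{g,\beta}$ be Costello's stack [Co] of prestable curves whose components are labelled by elements of $\Lambda$ with sum $\beta$. The labelling must be *stable*: each rational component with label $0$ has at least three node branches. This stack is of finite type and étale over the stack of prestable curves.

Let $\mathcal R_{g,\beta}$ parametrize such a curve together with an $SL_r$-bundle $V$ and a line bundle $H$ of degree $h(\text{label})$ on each component. It is smooth over $\mathfrak M_{g,\beta}$. A class or complex on it is **$H$-free** if it is pulled back from the analogous stack without $H$.

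Each target gives a map $M_g(Z,\beta)\to\mathcal R_{g,\beta}$ with $V=f^*T_Z$. The virtual tangent bundle is the pullback of
$$\mathcal T=T_{\mathfrak M_{g,\beta}}+R\pi_*V,$$
where $\pi$ is the universal curve. Put $\mathcal R_\beta=\mathcal R_{0,\beta}$ and
$$\mathcal V=\bigoplus_{\beta\ne0}H^{2(r-3)}(\mathcal R_\beta),\qquad \mathrm{GW}_Z(v)=\sum_\beta\int_{[M_0(Z,\beta)]^{\rm vir}}v_\beta\quad(v\in\mathcal V).$$

Besides the standard axioms of Gromov–Witten theory, we use three results.

**(T1)** In Borel–Moore homology of Artin stacks, virtual pullback commutes with pushforward along proper morphisms of Deligne–Mumford type [Kh]. See [Ma] and [BS, Appendix B] for Chow groups.

**(T2)** The virtual Kawasaki–Riemann–Roch formula [To]. Let $IM$ be the inertia stack of $M=M_g(Z,\beta)$, with tautological automorphism $\tau$ and with the $\tau$-fixed part of the obstruction theory. Put $\mathrm{ch}_\tau W=\sum_\zeta\zeta\,\mathrm{ch}(W_\zeta)$, where $W_\zeta$ is the $\zeta$-eigenpart. Then
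$$\chi(M,W)=\int_{[IM]^{\rm vir}}\frac{\mathrm{ch}_\tau(W)\,\mathrm{td}(\mathcal T^{\rm fix})}{\mathrm{ch}_\tau\lambda_{-1}\big((\mathcal T^{\rm mov})^\vee\big)}.\tag{2}$$
For toric targets we take the degree zero term on the right. This case follows by applying virtual localization [GP, Qu] to both sides and using the formula on the proper stack $M^T$, since $(IM)^T=I(M^T)$.

**(T3)** For $\mathcal O_{\mathbb P^1}(-1)^{\oplus2}$ in degree $m$, the genus zero and genus one invariants are $1/m^3$ and $1/(12m)$; see [GP].

## 3. Weighted simplification

Let $g\le1$. A morphism $c:C''\to C'$ of prestable curves is a *contraction* if $Rc_*\mathcal O=\mathcal O$. Equivalently, its stabilization as a map to $C'$ is an isomorphism.

Let $\mathfrak H=\mathfrak H_{g,\beta}^{g',\gamma}$ be the stack parametrizing:

- a curve $C'\in\mathfrak M_{g',\gamma}$, with components $C'_v$ and labels $\gamma_v$;
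- a genus $g$ stable map $\varphi:C\to C'$;
- an automorphism $\tau$ of $\varphi$ such that $C/\tau\to C'$ is a contraction.

The *weight* $m_v$ is the degree of $\varphi$ over $C'_v$, and we require $\sum m_v\gamma_v=\beta$. The weights are positive, so $\mathfrak H$ is empty unless $g'\le g$ and $h(\gamma)\le h(\beta)$.

**Lemma 3.1.** *The stack $\mathfrak H$ is smooth, and $\mathfrak H\to\mathfrak M_{g',\gamma}$ is proper of Deligne–Mumford type. For every target,*
$$IM_g(Z,\beta)=\coprod_{g',\gamma}M_{g'}(Z,\gamma)\times_{\mathfrak M_{g',\gamma}}\mathfrak H_{g,\beta}^{g',\gamma}.$$
*The virtual class of each piece is the virtual pullback of $[\mathfrak H]$.*

*Proof.* The stack $\mathfrak I$ of prestable curves with an automorphism of finite order is smooth, because taking invariants is exact. The quotient $C/\tau$ of a family is a prestable family, compatibly with base change. A contraction extends uniquely to any infinitesimal deformation of its source: the deformed target has structure sheaf $c_*\mathcal O$. Labels also extend uniquely. So $\mathfrak H\to\mathfrak I$ is étale, and $\mathfrak H$ is smooth.

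Label a component of $C$ by $0$ if $\varphi$ contracts it, and by $e\gamma_v$ if it covers $C'_v$ with degree $e$. This labelling is stable. For contracted components, that is the stability of $\varphi$. If a rational component of label $0$ covers $C'_v$, then $C'_v$ has at least three node branches. They lift to node branches of $C/\tau$, and only nodes of $C$ lie over nodes of $C/\tau$.

Hence $C$ has one of finitely many topological types, and a bounded power of $\tau$ preserves every component and node branch. This power has order at most $6$ on a component of label $0$, and at most $h(\beta)$ on any other component. So the order of $\tau$ is bounded, and therefore so are the weights.

Stable maps of bounded degree to the fibres of the universal curve form a proper Deligne–Mumford stack over $\mathfrak M_{g',\gamma}$, and so does its relative inertia. In genus $g'$, the isomorphisms form an open substack of these stable maps. It is also closed, being the image of a section of a separated morphism. Now $\mathfrak H$ is cut out of the relative inertia by the equation $\sum m_v\gamma_v=\beta$ and the condition that $C/\tau\to C'$ stabilize to an isomorphism. Both conditions are open and closed. This proves properness.

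Given a family $(f:C\to Z,\tau)$ in $IM_g(Z,\beta)$, descend $f$ to $C/\tau$ and stabilize it to $f':C'\to Z$. The induced $\varphi:C\to C'$ is stable, since $\mathrm{Aut}(\varphi)\subset\mathrm{Aut}(f)$. Conversely, given $(f',\varphi,\tau)$, the map $f'\circ\varphi$ is stable because the labelling of $C$ is stable. These constructions are inverse by the uniqueness of stabilization [BM].

Finally, $(R\varphi_*\mathcal O_C)^\tau=\mathcal O_{C'}$. So pullback by $\varphi$ identifies $R\pi'_*f'^*T_Z$ with $(R\pi_*f^*T_Z)^\tau$. The first complex gives the obstruction theory of $M_{g'}(Z,\gamma)$ over $\mathfrak M_{g',\gamma}$. The second gives that of $IM$ over $\mathfrak I$, and hence over $\mathfrak H$. ∎

Let $J(m)$ be the number of elements of order $m$ in $(\mathbb Z/m)^2$.

**Proposition 3.2.** *(a) For each perfect complex $W$ on $\mathcal R_\beta$ there is $v_W\in\mathcal V$ such that $\chi(M_0(Z,\beta),W)=\mathrm{GW}_Z(v_W)$ for all targets.*

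*(b) There is $u_\beta\in\mathcal V$ such that, for all targets,*
$$\chi(M_1(Z,\beta),\mathcal O)=\sum_{m\gamma=\beta}\frac{J(m)}mN_{1,\gamma}(Z)+\mathrm{GW}_Z(u_\beta).$$

*Proof.* Consider the proper map of smooth stacks
$$\rho:\mathcal R_{g',\gamma}\times_{\mathfrak M_{g',\gamma}}\mathfrak H\to\mathcal R_{g',\gamma}.$$
Its source carries the object $(C,\varphi^*V,\varphi^*H)$ of $\mathcal R_{g,\beta}$, together with the automorphism $\tau$. So the integrand of (2) is pulled back from a class $\vartheta$ on the source, independent of $Z$. By Lemma 3.1 and (T1), the piece indexed by $(g',\gamma)$ contributes
$$\int_{[M_{g'}(Z,\gamma)]^{\rm vir}}\rho_*\vartheta .$$
The pieces with $g'=0$ define $v_W$ and $u_\beta$.

If $g'=1$, the virtual dimension is zero, so only the degree zero part of $\rho_*\vartheta$ matters. It is locally constant, and we may compute it over a smooth $C'$.

There, stability forces $C$ to be smooth. So $\varphi$ is a connected étale $\mathbb Z/m$-cover with generator $\tau$, and $\beta=m\gamma$. There are $J(m)$ such covers, each with $m$ automorphisms. The translation $\tau$ acts trivially on $H^*(C,T_C)$. Each eigenpart of $R\Gamma(C,\varphi^*V)$ is $R\Gamma(C',V\otimes L)$ with $\deg L=0$, which has rank zero. Thus $\vartheta$ has constant term $1$, and $\rho_*\vartheta$ has constant term $J(m)/m$. ∎

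The Dirichlet series of $J(m)/m$ and $\sigma(d)/d$ are $\zeta(s-1)/\zeta(s+1)$ and $\zeta(s)\zeta(s+1)$. Therefore
$$\sum_{md=e}\frac{J(m)}m\cdot\frac{\sigma(d)}d=\sigma(e).\tag{3}$$

**Proof of Theorem B.** The modular forms $E_4$ and $E_6$ are sections of $\mathbb E^4$ and $\mathbb E^6$ on $\overline M_{1,1}$ with no common zero. Pull them back to one-pointed prestable curves. They do not depend on the marked point, as translations show on the dense locus of smooth curves. So they descend to unmarked curves.

Their Koszul complex gives $(1-\mathbb E^4)(1-\mathbb E^6)=0$ in the $K$-theory of $M_1(X,\beta)$. That is, $(1-\mathbb E)^2p(\mathbb E)=0$.

Since $H^1(C,\mathcal O)^\tau=H^1(C',\mathcal O)$, the automorphism $\tau$ acts nontrivially on $\mathbb E$ exactly when $g'=0$. On those pieces $\mathrm{ch}_\tau(1-\mathbb E)$ is invertible, so $\mathrm{ch}_\tau\,p(\mathbb E)=0$. On the pieces with $g'=1$, it has constant term $p(1)=24$. The proof of Proposition 3.2 now gives
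$$\chi(M_1(X,\beta),p(\mathbb E))=24\sum_{m\gamma=\beta}\frac{J(m)}mN_{1,\gamma}.$$
By (3), this is the stated formula. Integrality of $24\nu_\beta$ follows by induction on $h(\beta)$. ∎

## 4. The Pandharipande–Zinger numbers

From now on $r=5$. A *chain* is a tuple $\Gamma=(\gamma_1,\dots,\gamma_k)$ of nonzero elements of $\Lambda$, with $1\le k\le3$. Its sum is denoted $|\Gamma|$.

Let $\mathcal D_\Gamma$ parametrize an object of $\mathcal R_{|\Gamma|}$ with $k-1$ chosen nodes that cut it into an ordered chain of pieces with total labels $\gamma_i$. It is smooth, and finite and unramified over $\mathcal R_{|\Gamma|}$ of codimension $k-1$.

Write $\omega$ for the relative dualizing sheaf and for its first Chern class. Write $\pi_i,\omega_i$ for the $i$-th piece, and put $c_j=c_j(V)$. For $k=2$, let $\psi_1,\psi_2$ be the cotangent classes at the node. Set
$$\kappa=\pi_*(c_2+2\omega^2),\qquad\kappa_i=\pi_{i*}(c_2+2\omega_i^2),\qquad\theta_i=\kappa_i+\psi_1+\psi_2,\qquad\mathcal N=V-T_\pi-\pi^*\mathcal T,$$
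where $T_\pi$ is the relative tangent complex. Grothendieck–Riemann–Roch gives $\kappa=-c_1(\mathcal T)$.

### The definition

The numbers of [PZ, §1.2] stand for integrals $\langle\alpha\rangle_\Gamma$ over embedded curves of type $\Gamma$. Insertions $\mu\in H^*(X)$ are pulled back to the curve. In our notation they are
$$n_\beta(\tilde\psi^a\mu)=\langle\pi_*(\omega^a\mu)\rangle_\beta,\qquad n_\beta(\tilde\psi^a\mu,\mu')=\langle\pi_*(\omega^a\mu)\,\pi_*\mu'\rangle_\beta,\qquad m_{\gamma_1\gamma_2\gamma_3}=\langle1\rangle_{\gamma_1\gamma_2\gamma_3},$$
and, for $k=2$, the numbers $\langle\pi_{2*}(\omega_2^a\mu)\rangle$, $\langle\mu|_{\rm node}\rangle$ and $\langle\psi_2\rangle$. Insertions on the first piece are defined by reversing the chain. For arbitrary $X$, the numbers are defined by three groups of rules.

**(R1) Multiple covers.** For $l=1,2$,
$$N_{0,\beta}(\mu_1,\dots,\mu_l)=\sum_{d\gamma=\beta}d^{\,l-3}\Big\langle\prod_i\pi_*\mu_i\Big\rangle_\gamma .$$
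Correspondingly, define $\Sigma_\gamma\in H^4(X)$ by $\mathrm{ev}_*[\overline M_{0,1}(X,\beta)]^{\rm vir}=\sum_{d\gamma=\beta}d^{-2}\Sigma_\gamma$.

**(R2) Tautological relations.** The classes $\omega$, $\omega_i$ and $\psi_i$ are eliminated by integrating the identities
$$h(\beta)^2\omega=\pi^*\pi_*H^2-2h(\beta)H+\sum_{\gamma_1+\gamma_2=\beta}h(\gamma_1)^2D_{\gamma_1\gamma_2},\qquad\pi_*\omega^2=-\delta .$$
Here $\delta$ is the divisor of nodal curves, and $D_{\gamma_1\gamma_2}$ is the divisor in the universal curve swept out by the second piece. Chern classes of $\mathcal T$ and $\mathcal N$ are expanded by Grothendieck–Riemann–Roch. All of these are identities of classes valid in any family of genus zero curves (compare [LP]).

**(R3) Meeting relations.** We write the case-by-case recursions of [PZ] as generating series. Square brackets denote formal basis vectors indexed by tuples of classes. Inside them, $\mathbf 1$ means $\gamma_1$, $\mathbf{12}$ means $\gamma_1+\gamma_2$, and so on. The symbol $\sum_k$ denotes the sum over chains of length $k$, and omitted subscripts are that chain. Put
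$$\varepsilon=\pi_{2*}(\omega_2H)+H|_{\rm node}+h(\gamma_2)\theta_2 .$$
For $\mu\in H^4(X)$, the relations are:

$$\begin{aligned}\sum\nolimits_2\langle\pi_*\Sigma_{\gamma_1}\,\pi_*\mu\rangle_{\gamma_2}[\mathbf1,\mathbf2]={}&\sum\nolimits_2\langle\pi_{2*}\mu\rangle\big([\mathbf1,\mathbf2]-[\mathbf{12},\mathbf2]\big)\\&-\sum\nolimits_2\langle\pi_{1*}\mu+\pi_{2*}\mu\rangle[\mathbf1,\mathbf{12}]-\sum\nolimits_1\langle\kappa\,\pi_*\mu\rangle[\mathbf1,\mathbf1],\end{aligned}\tag{4}$$

$$\begin{aligned}\sum\nolimits_2\Big(\int_X H\Sigma_{\gamma_1}\Sigma_{\gamma_2}\Big)[\mathbf1,\mathbf2]={}&\sum\nolimits_2\Big(\langle H|_{\rm node}\rangle[\mathbf1,\mathbf2]+\langle\varepsilon\rangle\big([\mathbf2,\mathbf{12}]+[\mathbf{12},\mathbf2]\big)\Big)\\&+\sum\nolimits_3h(\gamma_2)\langle1\rangle\big([\mathbf{12},\mathbf{23}]+\tfrac12[\mathbf2,\mathbf{123}]+\tfrac12[\mathbf{123},\mathbf2]\big)\\&+\sum\nolimits_1\langle\pi_*(Hc_2(\mathcal N))\rangle[\mathbf1,\mathbf1],\end{aligned}\tag{5}$$

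$$\begin{aligned}\sum\nolimits_3\langle\pi_{2*}\Sigma_{\gamma_3}\rangle_{\gamma_1\gamma_2}[\mathbf1,\mathbf2,\mathbf3]={}&\sum\nolimits_3\langle1\rangle\big([\mathbf1,\mathbf2,\mathbf3]-[\mathbf1,\mathbf2,\mathbf{23}]-[\mathbf1,\mathbf{23},\mathbf2]-[\mathbf1,\mathbf{23},\mathbf3]\\&\qquad+[\mathbf{12},\mathbf3,\mathbf2]-[\mathbf{12},\mathbf3,\mathbf{23}]+[\mathbf2,\mathbf3,\mathbf{12}]-[\mathbf2,\mathbf3,\mathbf{123}]\big)\\&+\sum\nolimits_2\Big(\langle\theta_1\rangle\big([\mathbf1,\mathbf2,\mathbf1]-[\mathbf1,\mathbf2,\mathbf{12}]\big)-\langle\kappa_2\rangle[\mathbf1,\mathbf2,\mathbf2]\Big).\end{aligned}\tag{6}$$

Each relation determines the first number on its right side from its left side and numbers of smaller total degree. So the rules form a recursion. Finally,
$$a_\beta=\langle2c_2(\mathcal T)-c_1(\mathcal T)^2\rangle_\beta=-\langle\pi_*(c_3+\omega c_2+\omega^3)\rangle_\beta+\sum_{\gamma_1+\gamma_2=\beta}\langle\psi_2\rangle_{\gamma_1\gamma_2}.$$

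As a check on conventions, for $\mathcal O_{\mathbb P^2}(-1)^{\oplus3}$ these rules give $(a_1,a_2,a_3)=(-3,3,24)$. With $N_{1,d}=(-1)^d/(8d)$, this yields $n_{1,d}=0,0,-1$ for $d=1,2,3$, as in [PZ, Table 1].

### Two structural facts

**Lemma 4.1.** *Each Pandharipande–Zinger number whose insertions are polynomials in $H,c_2,c_3$ equals $\mathrm{GW}_X(v)$ for some $v\in\mathcal V$. The same formula, with the same $v$, holds for any target carrying numbers that satisfy (R1)–(R3).*

*Proof.* The recursion is linear, with coefficients depending only on $(\Lambda,h)$. Its inputs are the numbers in (R1) and the left sides of (4)–(6).

Apply (4) with $\mu=\Sigma_{\gamma_3}$, and use $\pi_*\omega^2=-\delta$. This expresses the left side of (6) through numbers $\langle\pi_*\Sigma_{\gamma'}\,\pi_*\Sigma_{\gamma_3}\rangle_\gamma$ and $\langle\pi_*c_2\,\pi_*\Sigma_{\gamma_3}\rangle_\gamma$.

Put $\widetilde\Sigma_\gamma=\mathrm{ev}_*[\overline M_{0,1}(X,\gamma)]^{\rm vir}$. After Möbius inversion of (R1), every input is a universal combination of one- and two-point invariants with polynomial insertions, and of the numbers
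$$N_{0,\gamma_2}(\widetilde\Sigma_{\gamma_1},\mu),\qquad\int_XH\widetilde\Sigma_{\gamma_1}\widetilde\Sigma_{\gamma_2},\qquad N_{0,\gamma_2}(\widetilde\Sigma_{\gamma_1},\widetilde\Sigma_{\gamma_3}),$$
with $\mu$ a combination of $H^2$ and $c_2$. The former are the values of $\mathrm{GW}_X$ on classes $\prod\pi_*\mu_i$. By the splitting axiom, the latter are its values on the pushforwards from $\mathcal D_\Gamma$ of $\pi_{2*}\mu$, $H|_{\rm node}$ and $1$. ∎

**Lemma 4.2.** *Put $\xi=\pi_*(\omega H)$. The space $H^4(\mathcal R_\beta)$ is spanned by the pushforwards of the following classes from the $\mathcal D_\Gamma$ with $|\Gamma|=\beta$:*

- *for $k=1$: $(\pi_*c_2)^2,\ \pi_*c_3,\ \pi_*(\omega c_2),\ \pi_*\omega^3,\ \xi\,\pi_*c_2,\ \xi^2$;*
- *for $k=2$: $\psi_1,\ \psi_2,\ \pi_{1*}c_2,\ \pi_{2*}c_2,\ \xi$;*
- *for $k=3$: $1$.*

*The $H$-free classes are spanned by those not involving $\xi$.*

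*Proof.* Curves with three or more nodes have codimension three, so we may discard them. By stability, the remaining strata are indexed by chains up to reversal.

After ordering the components, a stratum fibres over $B\mathrm{Aut}(C)$ with fibre the stack of pairs $(V,H)$ on $C$. The cohomology of this fibre is generated by the Künneth components of the Chern classes. This is [AB] for $\mathbb P^1$, and it follows for a chain by gluing the fibres of the bundles at the nodes.

For $k=1$, the ring $H^*(B\mathrm{Aut}(C))$ is generated by $\pi_*\omega^3$. For $k=2$, it is generated by $\psi_1,\psi_2$. By Leray–Hirsch, the listed classes span $H^{6-2k}$ of the ordered stratum. The Gysin sequences of the stratification finish the proof. The same argument applies without $H$. ∎

## 5. Toric tests

### Geometry

Let $Y_k$ be the toric small resolution of $xy=z_0\cdots z_k$ with charts $U_0,\dots,U_k$. The chart $U_i$ has coordinates $x_i,y_i$ and $z_j$ for $j\neq i$. The gluing is
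$$z_i=x_iy_i,\qquad y_{i-1}x_i=1 .$$
Let $Y=Y_k\times\mathbb A^s$, with coordinates $z_{k+1},\dots,z_{k+s}$ on the second factor. For now we use the full torus. Let $t_i$ be the weight of $\partial/\partial z_i$ and $w_i$ the weight of $\partial/\partial y_{i-1}$. Then $t_i=w_{i+1}-w_i$ for $0<i<k$.

Complete connected curves lie in fibres of $z:Y\to\mathbb A^{k+s+1}$. Each fibre is a chain of rational curves with affine ends. It has a node $p_i=\{x_i=y_i=0\}$ for each $i\le k$ with $z_i=0$. Let $e_1,\dots,e_k$ be the classes of the complete components of the central fibre, and put $\alpha_{ij}=e_{i+1}+\dots+e_j$ for $0\le i<j\le k$.

The divisor $\{z_i=0\}$ splits into the parts $L_i$ and $R_i$ to the left and right of $p_i$, so $L_i+R_i=t_i$. The transverse intersection $S_{ij}=R_i\cap L_j$ is a family of curves of class $\alpha_{ij}$,
$$\pi:S_{ij}\to B_{ij}=\{z_i=z_j=0\}.$$
Let $s_i,s_j$ be the classes of its disjoint sections $p_i,p_j$. On $S_{ij}$ we have
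$$\omega=-s_i-s_j,\qquad L_i=s_i,\qquad R_j=s_j,\qquad R_p=t_p\ \ (p<i),\qquad L_q=t_q\ \ (q>j).\tag{7}$$
For $i<l<j$, the divisors $L_l$ and $R_l$ are vertical, and $s_iR_l=s_jL_l=0$.

We can now compute $\pi_*(R_pL_q)$. If the intervals $(p,q)$ and $(i,j)$ have exactly one common endpoint, let $l$ be the other endpoint of $(p,q)$. Then
$$\pi_*\big([S_{pq}]|_{S_{ij}}\big)=\begin{cases}0&\text{no common endpoint},\\ t_l&\text{one common endpoint, adjacent intervals},\\-t_l&\text{one common endpoint, nested intervals},\\-(t_i+t_j)&(p,q)=(i,j).\end{cases}\tag{8}$$

Let $d=\sum d_le_l$, and put $d_0=d_{k+1}=0$. A stable map $f$ of class $d$ lies over $z_l=0$ whenever $d_l\ne d_{l+1}$. The support of $d$ is an interval $\{i+1,\dots,j\}$. By (7), $f^*\mathcal O(R_i)$ and $f^*\mathcal O(L_j)$ have no sections. So families of such maps factor through $S_{ij}$, and their moduli space is proper over $B_{ij}$. In particular, $\overline M_{0,0}(Y,\alpha_{ij})=B_{ij}$ is smooth of the expected dimension.

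**Lemma 5.1.** *For $l=1,2$, the class $\mathrm{ev}_*[\overline M_{0,l}(Y,d)]^{\rm vir}$ vanishes unless $d=m\alpha_{ij}$. In that case it is $m^{l-3}$ times the class of the $l$-th fibre power of $S_{ij}$ over $B_{ij}$.*

*Proof.* If $d$ is not of this form, its coefficients jump at three or more indices. The image of $\mathrm{ev}$ then has dimension less than the virtual dimension.

Otherwise the image lies in the fibre power, which is irreducible of exactly the virtual dimension. Over a general point of $B_{ij}$, the variety $Y$ is locally the product of $Y_1=\mathcal O_{\mathbb P^1}(-1)^{\oplus 2}$ and a torus. The coefficient follows from (T3) and the divisor equation. ∎

**Lemma 5.2.** *The invariant $N_{1,d}(Y)$ vanishes unless $d=m\alpha_{ij}$, and*
$$N_{1,m\alpha_{ij}}(Y)=\frac1{24m}\Big(2+(t_i+t_j)\sum_{l\neq i,j}\frac1{t_l}\Big).\tag{9}$$

*Proof.* Replacing $Y$ by the union of the charts $U_i,\dots,U_j$, we may assume that $d$ has full support. Write $S=S_{0k}$, $B=B_{0k}$ and $\lambda=c_1(\mathbb E)$.

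*Reduction to $s=0$.* The boundary relation for $\lambda$ gives
$$\int_{[\overline M_{1,0}(Y,d)]^{\rm vir}}\lambda=\frac1{24}\int_{[\overline M_{0,2}(Y,d)]^{\rm vir}}\mathrm{ev}^*[\Delta_Y].$$
By Lemma 5.1 this vanishes unless $d=m\alpha_{0k}$. In that case, the excess intersection formula and (8) give
$$\frac1{24m}\int_{S\times_BS}[\Delta_Y]=\frac1{24m}\int_SR_0L_k\,e(T_B)=-\frac{t_0+t_k}{24m}.$$
Multiplying the target by a line of weight $t$ inserts the factor $1-\lambda/t$. So the lemma for $(k,s)$ implies it for $(k,s+1)$.

*Induction on $k$.* The case $k=1$, $s=0$ is (T3). Let $k\ge2$ and $s=0$. Pushing the virtual class to $B=\mathbb A^{k-1}$ gives
$$N_{1,d}=P/(t_1\cdots t_{k-1}),$$
where $P$ is a homogeneous polynomial of degree $k-1$.

For $0<l<k$, the open set $\{z_l\neq0\}\subset Y_k$ is $Y_{k-1}\times\mathbb G_m$, with $e_l$ and $e_{l+1}$ merged. So $P|_{t_l=0}$ vanishes if $d_l\ne d_{l+1}$, and is known by induction otherwise. In both cases it agrees with the claimed formula. Hence the difference between $N_{1,d}$ and its claimed value is a constant.

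*The constant.* We use a deformation argument as in [BKL, Mau]. Restrict to the subtorus $t_0=\dots=t_k=t$. The equivariant map
$$Y_k\to\mathbb A^{k+1}/\mathbb C(1,\dots,1)=\mathbb A^k$$
is smooth, as one sees in each chart. Let $I_0$ and $I_1$ be the genus one integrals of $1$ and $\lambda$ for its central fibre. The moduli space is proper over $\mathbb A^k$, and the general fibre has no complete curves. So $I_0=0$. Since $\lambda^2=0$, localization gives $N_{1,d}(Y_k)=-kI_1/t$.

Likewise, the threefold over a general line through $0\in\mathbb A^k$ has invariant $-I_1/t$. Translate this line to general position. It stays transverse to the hyperplanes $z_i=z_j$, so the moduli spaces stay proper. The complete curves of the translated threefold are disjoint $(-1,-1)$-curves, one in each class $\alpha_{ij}$.

By (T3), $-I_1/t$ is $1/(12m)$ for $d=m\alpha_{0k}$ and zero otherwise. So $N_{1,d}(Y_k)$ specializes to $k/(12m)$ or zero. The claimed formula has the same specialization, and the constant vanishes. ∎

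### The tests

For a chain $\Gamma$ of length $k$, the **test** $Z_\Gamma$ is $Y_k\times\mathbb A^{3-k}$, with $e_i$ labelled $\gamma_i$. We use the rank four torus $T$ preserving the volume form, on which $t_0+t_1+t_2+t_3=0$.

Let $H$ be the line bundle of degree $h(\gamma_i)$ on $e_i$. Linearize it, and twist it by the character of an extra factor $\mathbb G_m$ acting trivially on $Z_\Gamma$. Write $B_\Gamma=B_{0k}\cong\mathbb A^2$.

Stable maps with support $\{i+1,\dots,j\}$ lie in the open set $U_i\cup\dots\cup U_j$, which is the test for $(\gamma_{i+1},\dots,\gamma_j)$. Thus every invariant of $Z_\Gamma$ is a sum, over consecutive subchains, of contributions of maps with full support.

Define the *embedded numbers* $\langle\alpha\rangle_{\Gamma'}$ of a test by integrating $\alpha$ over the preimage in $\mathcal D_{\Gamma'}$ of the surfaces $B_{ij}$. For $v\in\mathcal V$, put
$$n_{Z_\Gamma}(v)=\sum_{i<j}\int_{B_{ij}}v .$$

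**Lemma 5.3.** *The embedded numbers of a test satisfy (R1)–(R3). The resulting numbers $n_{1,\beta}$, defined by (1), are zero.*

*Proof.* Rule (R1) is Lemma 5.1. That lemma also shows that $\Sigma_\gamma$ is the sum of the $[S_{ij}]$ with label $\gamma$. Rule (R2) consists of identities of classes, which hold equivariantly.

For (R3), note that $\kappa=-c_1(T_{B_{ij}})=t_i+t_j$ on $B_{ij}$. For $i<j<l$, the curves of type $(\alpha_{ij},\alpha_{jl})$ form the line $D=\{z_i=z_j=z_l=0\}$. On it $\psi_1+\psi_2=-t_j$, so $\theta_1=t_i$ and $\theta_2=t_l$. Chains in the opposite order are treated by reflection.

*Relation (4).* Multiply (8) by $\pi_*\mu$ and integrate over $B_{ij}$. A factor $t_l$ restricts the integral to the line $z_l=0$. Adjacent intervals give the term $[\mathbf1,\mathbf2]$. The two kinds of nesting give $[\mathbf{12},\mathbf2]$ and $[\mathbf1,\mathbf{12}]$. Equal intervals give $[\mathbf1,\mathbf1]$.

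*Relation (5).* Compute the products $[S_{pq}][S_{ij}]$ from (7).

- Disjoint intervals give zero.
- Adjacent intervals give the locus of nodes over $D$.
- For nested intervals with one common endpoint, $[S_{il}]|_{S_{jl}}=t_i(t_l+\omega+s_j)$. This gives $\langle\varepsilon\rangle$.
- Intervals that meet but have no common endpoint give $t_0t_3[S_{12}]$. This is the class of the middle component of the central fibre, and it gives the sum $\sum_3$.
- Equal intervals give $c_2(\mathcal N)$.

*Relation (6).* Integrate (8) over $D$, with $(j,l)$ in place of $(i,j)$. The intervals $(p,q)=(i,j),(i,l),(j,l)$ give $\theta_1,-\theta_1,-\kappa_2$. Any other contributing interval involves the fourth index $b$. Then $k=3$, and the contribution is $\pm\int_Dt_b=\pm1$. For $b=3,2,1,0$, these contributions are the four consecutive pairs of terms in the sum $\sum_3$ on the right of (6).

Finally, since $t_i+t_j=-c_1(T_{B_{ij}})$, formula (9) reads
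$$N_{1,m\alpha_{ij}}=\frac1{24m}\int_{B_{ij}}\big(2c_2(\mathcal T)-c_1(\mathcal T)^2\big).$$
So the second sum in (1) accounts for all of $F_1$. ∎

**Lemma 5.4.** *If $v\in\mathcal V$ and $\mathrm{GW}_{Z_\Gamma}(v)=0$ for every test, then $v=0$.*

*Proof.* By induction on $k$, the contribution of maps with full support vanishes for each $\Gamma$. Suppose $v\neq0$, and choose $\beta$ with $v_\beta\ne0$ and $h(\beta)$ maximal. If $|\Gamma|=\beta$, every class of full support other than $\alpha_{0k}$ has larger degree. Hence $v_\beta|_{B_\Gamma}=0$.

Take $k=1$ and put $u=w_1/2$, $a=t_0-u$, $b=t_1+u$. The Chern roots of $V$ are
$$2\eta,\quad a-\eta,\quad b-\eta,\quad t_2,\quad t_3,$$
where $\omega=-2\eta$, $\eta^2=u^2$ and $\pi_*\eta=1$. Therefore
$$\pi_*c_2=a+b,\qquad\pi_*c_3=2u^2-a^2-b^2,$$
$$\pi_*(\omega c_2)=6u^2+a^2+b^2+t_2^2+t_3^2,\qquad\pi_*\omega^3=-8u^2 .$$
The only relation among the variables is $a+b+t_2+t_3=0$, and $\xi$ involves the extra character. So the six classes in Lemma 4.2 have independent restrictions, and $v_\beta$ vanishes on the open stratum.

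Away from codimension two, $v_\beta$ is now pushed forward from the one-node strata. Its restriction to a test with $k=2$ is $t_1$ times the restriction of the class on the corresponding stratum. The five generators restrict to the independent forms
$$w_1,\quad-w_2,\quad t_0+t_1,\quad t_1+t_2,\quad\xi .$$
So the classes on these strata vanish too.

Thus $v_\beta$ is a combination of the classes of the two-node strata. Each restricts to $t_1t_2\neq0$ on its own $B_\Gamma$, and to zero on those belonging to other strata. So $v_\beta=0$, a contradiction. ∎

Let $v\in\mathcal V$ be $H$-free. Expand it by Lemma 4.2, and let $n_X(v)$ be the corresponding combination of Pandharipande–Zinger numbers. By Lemmas 4.1 and 5.3, there is $\Phi(v)\in\mathcal V$ with
$$n_Z(v)=\mathrm{GW}_Z(\Phi(v))$$
for $Z=X$ and for every test. By Lemma 5.4, $\Phi(v)$ does not depend on the expansion, so neither does $n_X(v)$. Applying Lemma 5.4 to $v'-\Phi(v)$ gives the following.

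**Corollary 5.5 (transfer).** *Let $v,v'\in\mathcal V$, with $v$ $H$-free. If $\mathrm{GW}_Z(v')=n_Z(v)$ for every test $Z$, then the same holds for $Z=X$.* ∎

## 6. An integral structure

Let $\mathcal K$ be the direct sum over $\gamma\ne0$ of the groups of $K$-classes of $H$-free perfect complexes on $\mathcal R_\gamma$. For $W\in\mathcal K$, let $\operatorname{ind}(W)\in\mathcal V$ be the component of $\mathrm{ch}(W)\,\mathrm{td}(\mathcal T)$ in $H^4$. Equivariant Riemann–Roch gives
$$n_{Z_\Gamma}(\operatorname{ind}W)=\sum_{i<j}\chi(B_{ij},W).$$

**Proposition 6.1.** *Let either $g=0$ and $W$ be an $H$-free perfect complex on $\mathcal R_\beta$, or $g=1$ and $W=\mathcal O$. There is $W'\in\mathcal K$ such that*
$$\chi(M_g(Z,\beta),W)=n_Z(\operatorname{ind}W')$$
*for every test $Z$. If $g=0$, we may take $W'-W$ to be supported on classes $\gamma$ with $h(\gamma)<h(\beta)$.*

*Proof.* For each chain $\Gamma$, push $W\otimes\mathcal O^{\rm vir}$ forward from the full-support part of $M_g(Z_\Gamma,\beta)$ to $B_\Gamma$. The result
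$$P_\Gamma\in K_T(B_\Gamma)=R(T)$$
is a Laurent polynomial with integer coefficients. The Euler characteristic for $Z_\Gamma$ is the sum of $\chi(B_{\Gamma'},P_{\Gamma'})$ over consecutive subchains $\Gamma'$.

We have $P_\Gamma=0$ if $h(|\Gamma|)>h(\beta)$. If $g=0$ and $h(|\Gamma|)=h(\beta)$, then $P_\Gamma$ is the restriction of $W\in\mathcal K$. In genus zero, we begin by subtracting these restrictions.

The family $(P_\Gamma)$ has two properties.

1. It is compatible with the reflection $x_i\leftrightarrow y_{k-i}$, which reverses $\Gamma$. For $k=1$, it is also invariant under each of $a\leftrightarrow b$, $u\mapsto-u$ and $t_2\leftrightarrow t_3$.
2. For $0<l<k$, the reduction of $P_\Gamma$ modulo $1-e^{-t_l}$ is a specialization of $P_{\Gamma'}$, where $\Gamma'$ is obtained by merging $\gamma_l$ and $\gamma_{l+1}$.

Property 1 comes from isomorphisms of the tests, which preserve the volume form after composition with an element of the full torus. Property 2 comes from restriction to $z_l\neq0$, as in Lemma 5.2. The restrictions to the $B_\Gamma$ of any element of $\mathcal K$ have both properties as well. We subtract such restrictions in three steps, using only classes $|\Gamma|$ for which the remainder is nonzero.

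*Length one.* The characters of $T$ are the $e^{ia+jb+lu}$ with $i+j+l$ even, multiplied by powers of $e^{t_2}$ and $e^{t_3}$. They satisfy the relation $e^{a+b+t_2+t_3}=1$. Put
$$A=e^a+e^b,\qquad U=e^u+e^{-u},\qquad G=e^{t_2}+e^{t_3}.$$
The ring of invariants of the three involutions is generated by $e^{\pm(a+b)}$, $G$, $U^2$, $AU$ and $A^2$. On $B_\Gamma$ we have
$$R\pi_*\omega^{-1}=U^2-1,\qquad R\pi_*V=U^2-1+G,\qquad R\pi_*(V\otimes\omega)=1-G-AU,$$
$$\textstyle\bigwedge^2G=e^{-a-b},\qquad\bigwedge^2(AU)=A^2+e^{a+b}(U^2-2).$$
Using products, duals and exterior squares, every invariant is therefore the restriction of an element of $\mathcal K$. After subtracting, $P_\Gamma=0$ for all chains of length one.

*Length two.* By property 2, $P_\Gamma=(1-e^{-t_1})Q_\Gamma$ with $Q_\Gamma\in R(T)$. On $\mathcal D_\Gamma$, the two cotangent lines and the two line bundles $\det R\pi_{i*}V$ have weights
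$$w_1,\quad-w_2,\quad-(t_0+t_1),\quad-(t_1+t_2).$$
These form a basis of the character lattice, permuted freely by the reflection. So every character $L$ comes from a line bundle on $\mathcal D_\Gamma$.

If $\gamma_1\ne\gamma_2$, the pushforward of this line bundle to $\mathcal R_{|\Gamma|}$ restricts to $(1-e^{-t_1})L$ on $B_\Gamma$. Such classes remove $P_\Gamma$, and by property 1 they also remove the polynomial of the reversed chain.

If $\gamma_1=\gamma_2$, then $Q_\Gamma$ is invariant under the reflection $L\mapsto\bar L$. So it is an integer combination of elements $L+\bar L$ and $L\bar L$. The first kind is obtained by pushforward from $\mathcal D_\Gamma$. The line bundle $L\otimes\bar L$ descends to $[\mathcal D_\Gamma/\mathbb Z_2]$, and pushforward from there gives the second kind.

These classes vanish on $B_{\Gamma'}$ for all other chains $\Gamma'$ of length at most two. After subtracting, $P_\Gamma=0$ in lengths one and two.

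*Length three.* Now $P_\Gamma=(1-e^{-t_1})(1-e^{-t_2})Q_\Gamma$. Push forward the structure sheaf of $\mathcal D_\Gamma$, or of $[\mathcal D_\Gamma/\mathbb Z_2]$ if $\gamma_1=\gamma_3$. It restricts to $(1-e^{-t_1})(1-e^{-t_2})$ for $\Gamma$ and its reverse, and to zero for all other chains. Subtracting an integer multiple, we arrange $Q_\Gamma(1)=0$. The remainder contributes $\chi(B_\Gamma,P_\Gamma)=Q_\Gamma(1)=0$.

The sum $W'$ of all the subtracted classes has the required properties. ∎

**Proposition 6.2.** *For every $W\in\mathcal K$, the number $n_X(\operatorname{ind}W)$ is an integer.*

*Proof.* We may assume that $W$ is a perfect complex on a single $\mathcal R_\beta$, and we induct on $h(\beta)$. Propositions 3.2(a) and 6.1 give $\mathrm{GW}_Z(v_W)=n_Z(\operatorname{ind}W')$ on all tests. By Corollary 5.5,
$$\chi(M_0(X,\beta),W)=n_X(\operatorname{ind}W)+n_X(\operatorname{ind}(W'-W)).$$
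The left side is an integer. The last term is an integer by induction. ∎

## 7. Proof of Theorem A

Let $A_\gamma=2c_2(\mathcal T)-c_1(\mathcal T)^2\in H^4(\mathcal R_\gamma)$, so that $a_\gamma=n_X(A_\gamma)$. Since
$$A_\gamma=24\operatorname{ind}(\mathcal O)-3\operatorname{ind}\big((\det\mathcal T-1)^2\big),$$
Proposition 6.2 gives $a_\gamma\in3\mathbb Z$.

Fix $\beta$, and define the $H$-free class
$$u'_\beta=\sum_{md\gamma=\beta}\frac{J(m)}{24md}\,A_\gamma .$$
Substitute (1) into Proposition 3.2(b) and use (3). For $Z=X$ and for every test, we obtain
$$\sum_{d\gamma=\beta}\sigma(d)\,n_{1,\gamma}(Z)=\chi(M_1(Z,\beta),\mathcal O)-\mathrm{GW}_Z(u_\beta)-n_Z(u'_\beta).\tag{10}$$

On a test, the left side vanishes by Lemma 5.3. By Proposition 6.1, the Euler characteristic equals $n_Z(\operatorname{ind}W')$, for one $W'\in\mathcal K$ independent of the test. So
$$\mathrm{GW}_Z(u_\beta)=n_Z(\operatorname{ind}W'-u'_\beta)$$
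on every test. By Corollary 5.5, this also holds on $X$. Then (10) becomes
$$\sum_{d\gamma=\beta}\sigma(d)\,n_{1,\gamma}=\chi(M_1(X,\beta),\mathcal O)-n_X(\operatorname{ind}W').$$

The right side is an integer by Proposition 6.2. The term with $d=1$ on the left is $n_{1,\beta}$, and all other terms have smaller degree. Induction on $h(\beta)$ gives $n_{1,\beta}\in\mathbb Z$. ∎

**Remark.** In every dimension, Proposition 3.2(b) and (3) show that the $\nu_\beta$ modulo $\mathbb Z$ are determined by genus zero integrals. For $r\ge6$ we do not obtain an explicit analogue of (1). Further tests would be needed, since multiple covers then occur as limits of embedded rational curves [PZ, §0.5].
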